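\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathcal C}
\newcommand{\Alg}{\mathbb A}
\newcommand{\TM}{\mathbb T}
\newcommand{\Fan}{\mathrm{Fan}}
\newcommand{\up}{\mathsf{up}}
\newcommand{\rt}{\mathsf{right}}
\newcommand{\nx}{\mathsf{next}}
\newcommand{\cross}{\mathsf{cross}}
\newcommand{\own}{\mathsf{owns}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}\ }

\begin{document}

\title[Largest-Neighbor Encodings]{Largest-Neighbor Encodings: Order-Invariant First-Order Logic Is Not Hanf-Local and Is Hard on Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

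\begin{abstract}
An order-invariant sentence may use a linear order on its input, provided that its truth value does not depend on the chosen order.
Grohe and Schwentick proved that order-invariant first-order logic is local in the sense of Gaifman.
Whether it is also local in the stronger sense of Hanf has remained open.

We show that it is not.
The counterexample lies in a class of locally bounded treewidth, and therefore separates order-invariant from plain first-order logic on a nowhere dense class.
We also show that model-checking for order-invariant first-order logic is $\mathrm{AW}[*]$-hard on this class.
All our sentences are order-invariant on all finite structures.
The proofs use an encoding that resembles Dreier's lacon-decompositions, in which a sparse graph is decoded by looking up largest neighbors, and make the decoding succeed under every order.
\end{abstract}

\maketitle

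\section{Introduction}

A graph that is stored in a computer comes with an order on its vertices.
A query may take advantage of this order, but its answer should be a property of the graph alone.
A first-order sentence with an additional relation symbol $<$ is called \emph{order-invariant} if, on every finite structure, it has the same truth value for all linear orders $<$ of the universe.

Gurevich observed that such sentences are more expressive than plain first-order logic (see~\cite[Chapter~5]{Lib04}), and further separations are due to Otto~\cite{Ott00} and Rossman~\cite{Ros07}.
These examples use dense structures such as Boolean algebras.
The order is known to give no additional power on strings and trees~\cite{BS09}, on classes of bounded treedepth~\cite{EEH17} and, by recent work, on classes of bounded shrubdepth~\cite{Aok26}.
We study two basic questions about this logic.

The first one concerns \emph{locality}, which comes in two strengths.
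A query is \emph{Gaifman-local} if, for some $r$, it does not distinguish two tuples of one structure whose $r$-neighborhoods are isomorphic.
It is \emph{Hanf-local} if, for some $r$, it does not distinguish two structures in which every $r$-neighborhood occurs equally often.
First-order logic has both properties~\cite{FSV95,Lib04}.
Grohe and Schwentick~\cite{GS00} proved that order-invariant first-order logic is Gaifman-local.
Its Hanf-locality has been open since then; see~\cite{Sch13} for a survey of the area.
Positive answers are known on restricted classes such as those listed above.
On strings, Hanf-locality holds even with arbitrary numerical predicates if the radius may be polylogarithmic~\cite{AvMSS12}.

The second question concerns \emph{model-checking}.
First-order sentences can be evaluated in fpt time on classes of locally bounded treewidth~\cite{FG01}, more generally on nowhere dense classes~\cite{GKS17}, and even on monadically dependent classes~\cite{DMT26}.
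Do these algorithms extend to order-invariant sentences?
This line of research was started by Engelmann, Kreutzer and Siebertz~\cite{EKS12}.
If the order is weakened to a successor relation, the problem is tractable on bounded expansion classes~\cite{Eic20}.
Ghasemi and Grange~\cite{GG26} recently solved it on bounded degree classes for a fragment of order-invariant logic.
For the full logic, we are not aware of any earlier hardness result on a nowhere dense class.

We answer both questions in the negative.

\subsection{Reading Largest Neighbors under an Arbitrary Order}

Our encoding resembles the \emph{lacon-decompositions} of Dreier~\cite{Dre23}.
Such a decomposition is a sparse bipartite graph between \emph{target} vertices and linearly ordered \emph{hidden} vertices.
It encodes a possibly dense graph on the target vertices, whose edges are found by looking up largest common neighbors.
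In~\cite{Dre23}, the order is a carefully chosen part of the decomposition, and the encoded graphs stay structurally simple.

We also have hidden vertices and a rule of consulting the largest neighbor, but the order is now chosen by an adversary.
This leaves the adversary surprisingly little freedom if the bipartite graph is a good expander.
Suppose there are $N$ hidden vertices.
In every order, most target vertices of degree $d$ have their largest neighbor roughly at position $N/d$ from the top.
Thus, by comparing largest neighbors, a formula can compare the degrees of two vertices that are far apart.
With this, it can compare binary numbers stored at distant places.

The adversary can still make a small fraction of the stored numbers unreadable.
We therefore build the encoding so that a formula notices when a number is unreadable, and so that a few missing numbers do no harm.

\subsection{Main Results}

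A \emph{labeled graph} is a finite structure with unary and binary relations.
Two labeled graphs $A,B$ are \emph{$r$-Hanf-equivalent} if there is a bijection $\theta$ between their universes such that, for every element $x$ of $A$, there is an isomorphism from the $r$-ball around $x$ to the $r$-ball around $\theta(x)$ that maps $x$ to $\theta(x)$.
A sentence is \emph{Hanf-local} if for some $r$ it does not distinguish $r$-Hanf-equivalent structures.

\begin{thm}\label{thm:hanf}
There are a class $\C$ of labeled graphs with locally bounded treewidth and an order-invariant first-order sentence $\chi$ such that, for every $r$, the class $\C$ contains two $r$-Hanf-equivalent structures of which exactly one satisfies $\chi$.
In particular, order-invariant first-order logic is not Hanf-local.
\end{thm}

Since plain first-order sentences are Hanf-local, we obtain what is, to our knowledge, the first separation of the two logics on a sparse class.

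\begin{cor}
Order-invariant first-order logic is strictly more expressive than first-order logic on a class with locally bounded treewidth, and hence on a nowhere dense class.
\end{cor}

The input of the \emph{order-invariant model-checking problem} on $\C$ is a structure $A\in\C$ and a sentence that is promised to be order-invariant.
The task is to evaluate the sentence on $A$, and the parameter is its length.

\begin{thm}\label{thm:hard}
The class $\C$ in Theorem~\ref{thm:hanf} can be chosen such that the following holds.
From a graph $G$ one can compute in polynomial time a structure $A_G\in\C$, and from a first-order sentence $\varphi$ one can compute an order-invariant sentence $\varphi^*$, such that
\[
G\models\varphi \iff A_G\models\varphi^* .
\]
Hence, the order-invariant model-checking problem on $\C$ is $\mathrm{AW}[*]$-hard.
\end{thm}

Thus, unless $\mathrm{FPT}=\mathrm{AW}[*]$, none of the algorithms in~\cite{FG01,GKS17,DMT26} extends to order-invariant sentences.
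In both theorems, invariance holds on all finite structures and not only on $\C$.
Our construction needs expanders of unbounded degree, so it says nothing about planar graphs or other bounded expansion classes.

\subsection{Techniques and Outline}

The proofs proceed in four steps.
\begin{itemize}
\item In Section~\ref{sec:largest}, we show that the position of the largest neighbor in a Ramanujan graph is predictable under every order.
\item In Section~\ref{sec:cores}, we assemble such graphs into \emph{cores} of large girth.
A core stores a matrix in an error-correcting code and contains many long cycles with named vertices.
We also construct two double covers of a core, which differ only in whether these cycles are twisted.
\item In Section~\ref{sec:decode}, we give fixed formulas that recover the matrix and detect the twist under every order.
So far, they are invariant only on cores.
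\item In Section~\ref{sec:tower}, we attach a certificate of bounded degree to a list of cores.
A plain first-order sentence checks the certificate, and this makes our sentences invariant everywhere.
The certificate is kept far away from the cores and does not record which core of the list is being queried.
\end{itemize}
We combine these steps in Section~\ref{sec:proofs}.

We borrow the following ideas.
Estimating the size of a set from its extreme element in a random order is a standard technique~\cite{Coh97}; here, expansion replaces the randomness of the order.
That a graph of large girth can force patterns in all of its orderings goes back to Ne\v{s}et\v{r}il and R\"odl~\cite{NR78}.
We obtain large girth by edge switching in the manner of Erd\H{o}s and Sachs~\cite{ES63}.
Our code is the low-degree extension, decoded along lines~\cite{BF90,BFLS91}.
Long sums are defined by guessing partial sums, as in Nepomnja\v{s}\v{c}i\u{\i}'s theorem~\cite{Nep70}.
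The certificate is a computation table, as in the proof of Trakhtenbrot's theorem~\cite[Chapter~9]{Lib04}.

\section{Preliminaries}\label{sec:prelim}

We write $[m]=\{1,\dots,m\}$ and identify the field $\F_p$ with $\{0,\dots,p-1\}$.
Logarithms are binary unless a base is given.
Distances, degrees and treewidth in a labeled graph refer to the underlying undirected graph.
The \emph{$r$-ball} around $x$ is the substructure induced by the elements at distance at most $r$ from $x$.
A class has \emph{locally bounded treewidth} if the treewidth of all its $r$-balls is bounded by a function of $r$.

\step{Samplers and Lifts.}
We call a $d$-regular bipartite graph a \emph{$d$-sampler} if the second largest singular value of its biadjacency matrix is at most $2\sqrt d$.
For $d>4$, such a graph is connected.
We use the Ramanujan graphs $X^{\ell,q}$ of Lubotzky, Phillips and Sarnak, or their bipartite double covers when they are not bipartite.

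\begin{prop}[\cite{LPS88}]\label{prop:lps}
Let $\ell,q$ be primes congruent to $1$ modulo $4$ with $q>\ell^8$.
In time polynomial in $q$, one can construct an $(\ell+1)$-sampler with girth at least $2\log_\ell q$ in which each side has $q(q^2-1)/2$ vertices.
\end{prop}

A \emph{$2$-lift} of a graph $K$ has vertex set $V(K)\times\{0,1\}$.
Every edge $uv$ of $K$ is either \emph{straight} and gives the two edges $(u,i)(v,i)$, or it is \emph{twisted} and gives the two edges $(u,i)(v,1-i)$.
The girth of a $2$-lift is at least the girth of $K$.

\begin{prop}[\cite{MSS15}]\label{prop:mss}
For $d\ge3$, every $d$-regular bipartite graph has a $2$-lift whose spectrum consists of the spectrum of the graph and further eigenvalues of absolute value at most $2\sqrt{d-1}$.
In particular, every $d$-sampler has a $2$-lift that is a $d$-sampler.
\end{prop}

\step{Cores and Fans.}
A \emph{core} is a connected graph with at least one edge in which every vertex has a label from a fixed finite set and a linear order on its incident edges.
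A $2$-lift inherits the labels and these orders.
A \emph{half-edge at $v$} is a pair $(v,e)$ where $e$ is an edge incident to $v$.

We represent a core $K$ by a labeled graph $\Fan(K)$.
Its elements are the half-edges of $K$ and the vertices of $K$, which we then call \emph{hubs}.
The relation $\own$ leads from $v$ to every half-edge at $v$.
The relation $\nx$ leads from a half-edge at $v$ to the following half-edge at $v$.
The symmetric relation $\cross$ joins the two halves of an edge.
Every half-edge at $v$ carries the label of $v$.
Adjacency and labels of $K$ are first-order definable in $\Fan(K)$, and so are the first neighbor of a vertex and the successor relation among its neighbors.

\section{Largest Neighbors in Samplers Are Predictable}\label{sec:largest}

Let $H$ be a linearly ordered set of size $N$ and let $\sigma\ge2$.
For $j\ge0$, let $T_j$ consist of the $\lceil N/\sigma^{2j+1}\rceil$ largest elements of $H$.
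For $j\ge1$, we call $T_{j-1}\setminus T_j$ the \emph{$j$th zone} of $H$.
If $j<j'$, then every element of the $j$th zone is smaller than every element of the $j'$th zone.

\begin{lem}\label{lem:zone}
Let $j\ge1$, $\sigma^{2j}\le d\le2\sigma^{2j}$ and $N\ge\sigma^{2j+1}$.
Consider a $d$-sampler with sides $L,H$ of size $N$ and any linear order on $H$.
Then all but at most $8N/\sigma$ vertices of $L$ have their largest neighbor in the $j$th zone.
\end{lem}

\begin{proof}
The number of vertices with a neighbor in $T_j$ is at most
\[
d|T_j|\le 2\sigma^{2j}\cdot 2N/\sigma^{2j+1}=4N/\sigma .
\]
It remains to count the vertices with no neighbor in $T_{j-1}$.
Let $\beta=|T_{j-1}|/N$, so that $d\beta\ge\sigma$.
The vector $\mathbf 1_{T_{j-1}}-\beta\mathbf 1$ is orthogonal to $\mathbf 1$ and has squared norm at most $\beta N$.
Its image under the biadjacency matrix therefore has squared norm at most $4d\beta N$.
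This image has the entry $-d\beta$ at every vertex with no neighbor in $T_{j-1}$.
Hence, there are at most $4N/(d\beta)\le4N/\sigma$ such vertices.
\end{proof}

\section{Constructing Cores of Large Girth}\label{sec:cores}

Our cores depend on an even number $m\ge m_0$, where $m_0$ is a constant large enough for all estimates below.
Let $p$ be the least prime larger than $m^2$, so that $p\le2m^2\le m^3$.
We set
\[
M=\lceil\log p\rceil,\qquad \sigma=p^4,\qquad g=\lfloor\sqrt m\rfloor .
\]
For $j\in[2M]$, let $\ell_j$ be the least prime congruent to $1$ modulo $4$ with $\ell_j\ge\sigma^{2j}$, and let $d_j=\ell_j+1$.
Let $q$ be the least prime congruent to $1$ modulo $4$ with $q^3\ge4p^m$, and let $N=q(q^2-1)/2$.
The prime number theorem for arithmetic progressions gives
\begin{equation}\label{eq:sizes}
\sigma^{2j}\le d_j\le2\sigma^{2j}\qquad\text{and}\qquad p^m\le N\le16p^m .
\end{equation}
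We have $\sigma^{4M+1}=2^{O(\log^2m)}$ and $q=2^{\Theta(m\log m)}$.
Therefore $N\ge\sigma^{4M+1}$, $q>\ell_j^8$ and $2\log_{\ell_j}q\ge3g$.
By Proposition~\ref{prop:lps}, we can construct for every $j\in[2M]$ a $d_j$-sampler with sides of size $N$ and girth at least $3g$.

\begin{def}\end{def}
\begin{defi}[Skeleton]
A \emph{skeleton} is a graph made of the following parts.
\begin{enumerate}
\item There are $N$ \emph{hidden} vertices and $N$ \emph{items}.
Every point $z\in\F_p^m$ is the \emph{address} of exactly one item.
The remaining items are \emph{spare}.
\item The items with addresses $z$ and $z+e_1$ are adjacent, where $e_1=(1,0,\dots,0)$.
This yields $p^{m-1}$ disjoint cycles of length $p$, which we call \emph{rings}.
\item Every item is the root of its own tree of depth two.
Its children are a \emph{ruler} and one \emph{record} for every pair $(a,b)\in\F_p^2$.
Each ruler and each record has $M$ children, called \emph{probes} and numbered $1,\dots,M$.
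The $i$th probe of a ruler has \emph{level} $2i-1$, and the $i$th probe of a record has level $2i$.
\item A \emph{block} consists of the $N$ probes that occupy the same position in the $N$ trees.
The edges between a block of level $j$ and the hidden vertices form a $d_j$-sampler.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:girth}
A skeleton with girth at least $g$ can be computed in time polynomial in $N$.
\end{lem}

\begin{proof}
We start with the graph described in (1)--(3) and add, for every block, a disjoint sampler of the appropriate degree with girth at least $3g$.
Since $p\ge3g$, this graph has girth at least $3g$.
For every block, we will add two perfect matchings: one between the block and the first side of its sampler, and one between the second side and the hidden vertices.
All degrees will stay below some $\Delta=2^{O(\log^2m)}$.
Hence, every $3g$-ball has at most $\Delta^{3g+1}<N/2$ vertices at all times.

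\step{Adding the Matchings.}
Suppose we have a partial matching between disjoint sets $X,Y$ of size $N$, and that the current graph has girth at least $3g$.
Let $x\in X$ and $y\in Y$ be unmatched.
We choose $x'\in X$ at distance greater than $3g$ from both $x$ and $y$.
If $x'$ is unmatched, we add the edge $x'y$, which creates no short cycle.

Otherwise, $x'$ is matched to some $y'$, and we replace $x'y'$ by the two edges $xy'$ and $x'y$.
A cycle through exactly one of the new edges contains an old path from $x$ to $y'$ or from $x'$ to $y$, and such a path has length at least $3g$.
A cycle through both new edges contains an old path from $x'$ to $x$ or to $y'$ that avoids the edge $x'y'$.
In the first case, this path has length greater than $3g$.
In the second case, it formed a cycle with $x'y'$ and therefore has length at least $3g-1$.
Thus the girth is still at least $3g$, and the matching has grown by one edge.
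We repeat this until all matchings are perfect.

\step{Contracting the Matchings.}
The matching edges form disjoint stars, and contracting them yields a skeleton.
A cycle of length $k$ in the skeleton comes from a cycle of length at most $3k$ before the contraction.
Hence $k\ge g$.
\end{proof}

We fix the skeleton computed by this lemma and store a matrix in it.
Let $U=[m]^{m/2}$ and view $U\times U=[m]^m$ as a subset of $\F_p^m$.
For a matrix $X\in\F_p^{U\times U}$, let $f_X\colon\F_p^m\to\F_p$ be the unique polynomial that has degree less than $m$ in every variable and agrees with $X$ on $[m]^m$.
Its total degree is at most $m(m-1)\le p-2$.
Since $\sum_{t\in\F_p}t^k=0$ for $0\le k\le p-2$, we have
\begin{equation}\label{eq:line}
f_X(x)=-\sum_{t\in\F_p\setminus\{0\}}f_X(x+ty)\qquad\text{for all }x,y\in\F_p^m .
\end{equation}

\begin{defi}[Matrix core]
The \emph{matrix core} $K(m,X)$ is the skeleton with the following labels.
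\begin{enumerate}
\item Every vertex is labeled as a hidden vertex, an item with an address, a spare item, a ruler, a record or a probe.
One hidden vertex is labeled as an \emph{origin}.
\item The $i$th probe of a record $(a,b)$ is labeled with the $i$th binary digits of the four field elements $a$, $b$, $a+b$ and $ab$.
We call these elements the four \emph{entries} of the record.
\item Below the item with address $z$, the records $(0,f_X(z)),(1,z_1),\dots,(m,z_m)$ are \emph{flagged}.
\end{enumerate}
At every record, the edges to its probes come first, in the order $1,\dots,M$.
All other edge orders are fixed arbitrarily.
\end{defi}

\begin{defi}[Double cores]
The \emph{double cores} $K^0_m$ and $K^1_m$ are the following $2$-lifts of $K(m,0)$.
In both, the edges of the trees are straight, and the sampler of every block is lifted to a sampler by Proposition~\ref{prop:mss}.
In $K^0_m$, all edges of the rings are straight.
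In $K^1_m$, exactly one edge of every ring is twisted.
\end{defi}

All these graphs are connected, because samplers are connected, and they have girth at least $g$.
A double core has two origins, $2N$ hidden vertices, and blocks of size $2N$.
Every address belongs to two of its items.
Every ring lifts to two cycles of length $p$ in $K^0_m$, and to one cycle of length $2p$ in $K^1_m$.

\section{Cores Can Be Decoded under Every Order}\label{sec:decode}

We now come to the main step of the proof.
For a matrix $X\in\F_p^{U\times U}$, let $D(X)$ be the directed graph on $U$, possibly with loops, that has an arc $(u,v)$ if and only if $X_{uv}\ne0$.

\begin{lem}\label{lem:decode}
The following sentences exist independently of $m$.
\begin{enumerate}
\item From a first-order sentence $\varphi$ about directed graphs, one can compute a sentence $\hat\varphi$ such that for all $m$, $X$ and all linear orders $<$,
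\[
(\Fan(K(m,X)),<)\models\hat\varphi\iff D(X)\models\varphi .
\]
\item There is a sentence $\hat\chi$ such that for all $m$, all $b\in\{0,1\}$ and all linear orders $<$,
\[
(\Fan(K^b_m),<)\models\hat\chi\iff b=1 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
We fix a matrix core or a double core $K$ and a linear order on $\Fan(K)$.
For a double core, we let $X=0$.
By ``definable'' we mean definable by a first-order formula that depends neither on $K$ nor on the order.

\step{Aligning Records.}
For a probe $\pi$, let $\lambda(\pi)$ be its largest hidden neighbor.
Our formulas will use a ruler $\rho$ as a parameter.
Let $R=\{\lambda(\pi)\mid\pi\text{ is a probe of }\rho\}$.
The \emph{rank} of a probe $\pi$ is the number of elements $h\in R$ with $h\le\lambda(\pi)$.
We can define that a probe has rank one.
We can also define that the ranks of $\pi$ and $\pi'$ are equal, or that the rank of $\pi'$ is larger by one.
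For example, the latter says that there is exactly one $h\in R$ with $\lambda(\pi)<h\le\lambda(\pi')$.

We say that a record is \emph{aligned} if its first probe has rank one and the rank increases by exactly one from each of its probes to the next.
An item is \emph{readable} if all its records are aligned.
Both notions are definable from $\rho$.

For every choice of $\rho$, the $i$th probe of an aligned record has rank exactly $i$.
Hence, an entry of one aligned record equals an entry of another if and only if the corresponding digits agree on all pairs of their probes with equal rank.
Equality of entries of aligned records is therefore definable.
So is their order as integers, by looking at the most significant digit in which they differ.

\step{Finding a Good Ruler.}
We call a ruler \emph{good} if fewer than $p^{m-1}$ items are unreadable with respect to it.
We show that a good ruler exists.

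An item is \emph{typical} if, for each of its probes $\pi$, the vertex $\lambda(\pi)$ lies in the zone of the hidden vertices given by the level of $\pi$.
There are $(p^2+1)M$ blocks, each of size at most $2N$.
By Lemma~\ref{lem:zone} and~\eqref{eq:sizes}, the number of items that are not typical is at most
\[
(p^2+1)M\cdot\frac{16N}{\sigma}\le\frac{256(p^2+1)M}{p^4}\,p^m<p^{m-1}.
\]
Let $\rho$ be the ruler of a typical item.
Then $R$ consists of one vertex from each of the zones $1,3,\dots,2M-1$.
The $i$th probe of any record of a typical item has its largest hidden neighbor in zone $2i$, and thus has rank $i$.
All typical items are therefore readable, and $\rho$ is good.

\step{Defining the Field and the Vector Space.}
Let $\rho$ now be an arbitrary ruler, and let $P\subseteq\F_p^m$ be the set of addresses of readable items.
We say that $\rho$ is \emph{adequate} if
\begin{itemize}
\item[(A1)] $P+P=\F_p^m$, and
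\item[(A2)] for every $x\in\F_p^m$ there is $y\in\F_p^m$ such that $x+ty\in P$ for all $t\in\F_p\setminus\{0\}$.
\end{itemize}
Every good ruler is adequate.
Indeed, in this case $P$ misses less than a $1/p$ fraction of all points.
Thus $P$ meets $x-P$ for every $x$, which gives (A1).
If $y$ is uniformly random, then so is $x+ty$ for every $t\ne0$, and the union bound gives (A2).

We claim that adequacy is definable.
We can say that $P\ne\emptyset$, so assume this holds.
Then there is an aligned record $(a,b)$ for every pair $a,b\in\F_p$.
We represent a field element by any aligned record that has it as its first entry.
Equality and order of field elements are definable, as shown above.
Addition and multiplication are definable by looking up the third and fourth entry of a suitable aligned record.
The number $m$ is the largest first entry of a flagged aligned record.
From the flagged records of a readable item with address $z$, we can define $f_X(z)$ and the map $j\mapsto z_j$.

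We represent a vector $z+z'\in P+P$ by a pair of readable items with addresses $z$ and $z'$.
Its coordinates are definable.
Now (A1) holds if and only if the set of represented vectors is closed under replacing one coordinate by an arbitrary field element, and this is a first-order statement.
If (A1) holds, we can quantify over all of $\F_p^m$ and define vector operations coordinate by coordinate.
Then (A2) is a first-order statement as well.

\step{Long Sums and Products.}
From now on, let $\rho$ be adequate.
Suppose that $h\colon[m]\to\F_p$ is definable, possibly with further parameters.
Then $\sum_{j}h(j)=c$ holds if and only if there is a vector $s$ with
\[
s_1=h(1),\qquad s_{j+1}=s_j+h(j+1)\ \text{ for }1\le j<m,\qquad s_m=c .
\]
Hence this sum is definable.
Nesting the construction three times, we can define sums over $[m]^3$.

The map $(j_1,j_2,j_3)\mapsto j_1+j_2m+j_3m^2$ from $[m]^3$ to $\F_p$ is surjective, because $m^3\ge p$.
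To sum a definable function over $\F_p$, we sum over $[m]^3$ and let only the lexicographically first preimage of every field element contribute.
Products over $\F_p$ are defined in the same way.

\step{Recovering the Matrix.}
By~\eqref{eq:line} and (A2), we have $f_X(x)=c$ if and only if there is a vector $y$ such that all points $x+ty$ with $t\ne0$ lie in $P$ and the values of $f_X$ at these points sum to $-c$.
Thus $f_X$ is definable on all of $\F_p^m$.
We represent $u\in U$ by the vector obtained by appending $m/2$ zeros.
The concatenation $(u,v)$ of two elements of $U$ is definable by arithmetic on the indices.
Altogether, we have a first-order interpretation of $D(X)$ that is correct for every adequate ruler.

The sentence $\hat\varphi$ says that there is an adequate ruler for which the interpreted graph satisfies $\varphi$.
Since an adequate ruler exists in every order, this proves (1).

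\step{Detecting the Twist.}
Let $K=K^b_m$.
We call a vector $z$ \emph{intact} if, for every $t\in\F_p$, there are two distinct readable items with address $z+te_1$.
In this case, let $v_t$ be the smaller of these two items with respect to $<$.
Let $s_z(t)=1$ if $v_t$ and $v_{t+1}$ are adjacent, and $s_z(t)=-1$ otherwise.
All of this is definable.
The sentence $\hat\chi$ says that there are an adequate ruler and an intact vector $z$ with
\[
\prod_{t\in\F_p}s_z(t)=-1 .
\]

Start at $v_0$ and follow the lifted ring for $p$ steps.
The walk changes between the smaller and the larger item of an address exactly in the steps with $s_z(t)=-1$.
It returns to $v_0$ if and only if $b=0$.
Hence, for every adequate ruler and every intact $z$, the product equals $(-1)^b$.
Moreover, there are $p^{m-1}$ rings, and a good ruler leaves fewer than $p^{m-1}$ items unreadable.
So for a good ruler there is an intact vector.
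This proves (2).
\end{proof}

\section{Converting Invariance on Cores to Invariance on All Structures}\label{sec:tower}

The sentences of Lemma~\ref{lem:decode} rely on their input being an expander with consistent labels.
On other structures, they may depend on the order.
We now add a certificate for the input that plain first-order logic can check.

We fix a number $c\ge1$ and an algorithm $\Alg$ that, given a binary string, either rejects or outputs a nonempty list $K_1,\dots,K_s$ of cores, each with exactly $c$ origins.

\step{The Machine.}
We turn $\Alg$ into a deterministic Turing machine $\TM$ with a single tape of fixed finite length, whose ends it can detect.
Initially, the tape holds symbols $0$, $1$ and blanks, and the head is on the first position.
The machine runs $\Alg$ on the string before the first blank.
It then enumerates the half-edges of the disjoint union of the output cores as $y_1,\dots,y_k$ and assigns $y_i$ to the $i$th tape position.
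The positions beyond $k$ are \emph{unused}.
Next, it performs the following \emph{tests} for every position $i$ of the tape.
\begin{itemize}
\item It visits position $i$ in a state that announces the label of $y_i$, or the special label ``unused'' if $i>k$.
\item For each $S\in\{\nx,\cross\}$, if $y_i$ exists and has an $S$-successor $y_j$, it puts a pebble on position $j$ and visits position $i$ in a state that announces ``the $S$-successor has the pebble''.
It removes the pebble afterwards.
Otherwise, it visits position $i$ in a state that announces ``there is no $S$-successor''.
\end{itemize}
The announcing states are used for nothing else.
After all tests, $\TM$ overwrites the whole tape with a new symbol $\checkmark$ and halts.
If $\Alg$ rejects or the tape is too short, it halts without writing $\checkmark$.
A halting configuration is its own successor.

\begin{defi}[Tower]
Let $w$ be an input on which $\Alg$ outputs $K_1,\dots,K_s$, and let $i\in[s]$ and $g\ge1$.
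Consider the run of $\TM$ on $w$, on a sufficiently long tape whose length is fixed in terms of $w$.
The \emph{tower} for $w$ with \emph{shaft length} $g$ and \emph{active core} $K_i$ is the following labeled graph.
\begin{enumerate}
\item For every tape position there is a path of \emph{cells} linked by a relation $\up$.
It consists of $g$ \emph{shaft cells}, followed by one \emph{table cell} for every configuration of the run.
All these cells carry the label of the assigned half-edge, or the label ``unused''.
\item Table cells of the same configuration and consecutive positions are linked by a relation $\rt$.
Every table cell has a \emph{machine label}, which gives its tape symbol and, if the head is there, the state.
\item In every row, the cells of the used positions are linked by $\nx$ and $\cross$ in the same way as their half-edges.
\item For every vertex $v$ of every core there is a hub, which owns the lowest cells of the half-edges at $v$.
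The hubs of $K_i$ are colored \emph{red}.
\end{enumerate}
\end{defi}

The tape length can be fixed such that the tower is computable in time polynomial in $g$, $|w|$ and the running time of $\Alg$ on $w$.
The choice of the active core affects only the color of the hubs.

The \emph{active part} of a structure is the substructure induced by the red hubs and the cells they own, restricted to the signature of fans.
For a tower, it is isomorphic to $\Fan(K_i)$.

\begin{lem}\label{lem:guard}
There is a first-order sentence $\gamma$, not using $<$, such that
\begin{enumerate}
\item every tower satisfies $\gamma$, and
\item the active part of every finite model of $\gamma$ is isomorphic to $\Fan(K)$ for a core $K$ that occurs in some output of $\Alg$.
\end{enumerate}
\end{lem}

\begin{proof}
We call a cell a \emph{bottom cell} if it has no $\up$-predecessor and a \emph{top cell} if it has no $\up$-successor.
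A \emph{start cell} is a table cell whose $\up$-predecessor is a shaft cell.

\step{The Sentence.}
We let $\gamma$ express the following conditions.
\begin{itemize}
\item[(G1)] Every element is exactly one of the following: a hub, a shaft cell, a table cell.
The relations $\up,\rt,\nx,\cross$ are partial injections on the cells.
Bottom cells are shaft cells.
Top cells and $\up$-successors of table cells are table cells.
Only cells carry core labels.
Every cell has exactly one core label, possibly ``unused'', and $\up$ preserves it.
\item[(G2)] Two cells linked by $\nx$ or $\cross$ agree on being bottom cells, top cells and table cells.
Their $\up$-successors and their $\up$-predecessors, if they exist, are linked in the same way.
\item[(G3)] Two cells linked by $\rt$ are table cells, and they agree on being start cells and top cells.
Their $\up$-successors, if they exist, are linked by $\rt$.
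Unless they are start cells, so are their $\up$-predecessors.
Exactly one start cell has no $\rt$-predecessor.
\item[(G4)] Every table cell has exactly one machine label.
Start cells hold $0$, $1$ or a blank.
The start cell without a $\rt$-predecessor holds the head in the initial state, and no other start cell holds a head.
The machine label above a table cell follows, by the transition rule of $\TM$, from the machine labels of this cell and its $\rt$-neighbors.
All top cells hold $\checkmark$.
\item[(G5)] If a table cell holds the head in an announcing state, then the announced statement is true of this cell.
\item[(G6)] The relation $\own$ leads from hubs to bottom cells that are not labeled ``unused'', and each such cell has exactly one owner.
Bottom cells linked by $\nx$ have the same owner.
Every hub owns exactly one cell without a $\nx$-predecessor.
\item[(G7)] The owners of two bottom cells linked by $\cross$ are both red or both not red.
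Exactly $c$ red hubs own a cell labeled as an origin.
\end{itemize}
These are first-order conditions, and every tower satisfies them.

\step{Recovering the Run.}
Consider a finite model of $\gamma$.
A \emph{column} is a maximal $\up$-path that begins at a bottom cell.
There may also be $\up$-cycles, but by (G1) they contain neither bottom cells nor start cells, and we will not need them.
Every column contains exactly one start cell.

By (G3), the start cells form one $\rt$-path and possibly some $\rt$-cycles.
Furthermore, two columns whose start cells are linked by $\rt$ have equally many table cells, and these are linked row by row.
Above a $\rt$-cycle of start cells there is never a head, so the tape symbols never change.
This contradicts that all top cells hold $\checkmark$.
Hence there is no such cycle, and the table cells of all columns form a single rectangle.

By (G4), this rectangle shows a run of $\TM$ that writes $\checkmark$.
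In this run, $\Alg$ outputs a list $K_1,\dots,K_s$, and all tests are performed.

\step{Recovering the Cores.}
By (G1) and (G5), the bottom cell of the $i$th column has the label of $y_i$, or is labeled ``unused'' if $i>k$.
Let $S\in\{\nx,\cross\}$.
By (G2), either no cell of the $i$th column has an $S$-successor, or all of them have one and these successors form another column.
In the second case, $S$ links table cells within the same row of the rectangle.
Consider the row in which $\TM$ performs the test for $i$ and $S$.
It contains at most one pebble.
So (G5) implies that $S$ leads from the $i$th to the $j$th column if and only if $y_j$ is the $S$-successor of $y_i$.

The used bottom cells are thus an exact copy of the half-edges of $K_1,\dots,K_s$.
By (G6), the hubs correspond bijectively to the maximal $\nx$-paths among these cells, that is, to the vertices of the cores.
Since cores are connected, the first part of (G7) says that each core is entirely red or not red at all.
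Since each core has exactly $c$ origins, exactly one of them is red.
\end{proof}

For a sentence $\psi$ about ordered fans, let $\psi^{\mathrm{act}}$ be obtained by restricting all quantifiers to the active part.

\begin{cor}\label{cor:invariant}
Suppose that, for every core $K$ in an output of $\Alg$, the truth value of $\psi$ on $\Fan(K)$ does not depend on the order.
Then $\gamma\land\psi^{\mathrm{act}}$ is order-invariant on all finite structures.
A tower with active core $K$ satisfies this sentence if and only if $\Fan(K)$ satisfies $\psi$.
\end{cor}

\begin{proof}
If $\gamma$ fails, the sentence is false in every order.
Otherwise, by Lemma~\ref{lem:guard}, its truth value is that of $\psi$ on some ordering of a fan $\Fan(K)$ as in the assumption, and $K$ does not depend on the order.
\end{proof}

\section{Proof of Theorems~\ref{thm:hanf} and~\ref{thm:hard}}\label{sec:proofs}

We apply Section~\ref{sec:tower} to two algorithms.
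The algorithm $\Alg_1$ takes an even number $m\ge m_0$ and a matrix $X\in\F_p^{U\times U}$, and outputs the single core $K(m,X)$.
Here $c=1$.
The algorithm $\Alg_2$ takes an even number $m\ge m_0$ and outputs the list $K^0_m,K^1_m$, finding the lifts of Proposition~\ref{prop:mss} by exhaustive search.
Here $c=2$.
Both accept only one fixed encoding of each input.
Let $\gamma_1$ and $\gamma_2$ be the sentences given by Lemma~\ref{lem:guard}.

We define $\C$ to be the class of all towers for $\Alg_1$ and $\Alg_2$ with shaft length $g=\lfloor\sqrt m\rfloor$, over the union of the two signatures.
For every $m$, it contains finitely many towers.

In a tower, hubs have \emph{height} zero and the $k$th cell of a column has height $k$.
A hub \emph{lies over} the corresponding core vertex, and the cells of a half-edge at $v$ lie over $v$.
Along an edge, the height changes by at most one.
Two adjacent elements of height at most $g$ either belong to the same unused column, or they lie over equal or adjacent vertices of the same core.

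\begin{lem}\label{lem:ltw}
The class $\C$ has locally bounded treewidth.
\end{lem}

\begin{proof}
Fix $r\ge1$.
Only finitely many towers in $\C$ have $g<4r+2$, so we may assume $g\ge4r+2$.
Cells have degree at most $8$.
An $r$-ball without a hub therefore has at most $8^{r+1}$ elements.

Any other $r$-ball is contained in the $2r$-ball around a hub $v$ of some core $K$.
The elements of this ball have height at most $2r$ and lie over vertices at distance at most $2r$ from $v$ in $K$.
Since $K$ has girth at least $4r+2$, these vertices induce a tree.
The corresponding part of $\Fan(K)$ consists of one path with an apex for every vertex of the tree, joined by bridges.
It thus has a tree decomposition with bags of size at most three.
In every bag, we replace each half-edge by the lowest $2r$ cells of its column.
This shows that the ball has treewidth less than $6r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hanf}]
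Let $\chi=\gamma_2\land\hat\chi^{\mathrm{act}}$.
By Lemma~\ref{lem:decode} and Corollary~\ref{cor:invariant}, this sentence is order-invariant.
Given $r$, we choose $m$ such that $g\ge2r+2$.
For $b\in\{0,1\}$, let $A_b$ be the tower for $\Alg_2$ and $m$ with active core $K^b_m$.
Then $A_1\models\chi$ and $A_0\not\models\chi$.
It remains to show that $A_0$ and $A_1$ are $r$-Hanf-equivalent.

The two structures have the same universe and differ only in the color of the hubs.
The cores $K^0_m$ and $K^1_m$ both have the vertex set $V(K(m,0))\times\{0,1\}$, and in both the half-edges at $(v,i)$ correspond to the half-edges at $v$.
Hence, every element lying over one of the two cores has a \emph{counterpart} of the same height that lies over the other.
Let $\theta$ map every element of height at most $r$ that lies over a core to its counterpart, and fix all other elements.
This is a bijection.

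Suppose $\theta$ fixes $x$.
Then $x$ has height greater than $r$, or its $r$-ball stays in the shaft of an unused column.
In both cases, the $r$-ball contains no hub and is therefore the same in $A_0$ and $A_1$.

Now suppose $x$ has height at most $r$ and lies over the vertex $(v,i)$ of $K^b_m$.
The vertices at distance at most $r$ from $v$ induce a tree $Q$ in $K(m,0)$, as the girth is at least $2r+2$.
In any $2$-lift, the preimage of $Q$ consists of two disjoint copies of $Q$ with no edges between them.
For $a\in\{0,1\}$, let $Q^a$ be the copy in $K^a_m$ that contains $(v,i)$.
The projection to $Q$ gives an isomorphism from $Q^b$ to $Q^{1-b}$ that preserves labels and edge orders.
It extends to the elements of height at most $2r$ that lie over these two trees, all of which are hubs or shaft cells.
This extension maps $x$ to $\theta(x)$.
It also preserves the color red, because $K^b_m$ is red in $A_0$ if and only if $K^{1-b}_m$ is red in $A_1$.
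Its domain and range contain the $r$-balls around $x$ and $\theta(x)$, respectively.
Hence, these balls are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $G$ be a graph with $n$ vertices, and let $m\ge m_0$ be the least even number with $m^{m/2}\ge n$.
By minimality, $m^m=n^{O(1)}$, and so $N\le16m^{3m}=n^{O(1)}$.
We identify $V(G)$ with a subset of $U$.
We set $X_{uv}=1$ if $uv\in E(G)$ or $u=v\in V(G)$, and $X_{uv}=0$ otherwise.

By Lemma~\ref{lem:girth} and Lagrange interpolation, $\Alg_1$ computes $K(m,X)$ in time polynomial in $n$.
Therefore, the tower $A_G\in\C$ for the input $(m,X)$ can be computed in polynomial time as well.

Given $\varphi$, we obtain $\psi$ by restricting all quantifiers to vertices with a loop and replacing every atom $E(x,y)$ by $E(x,y)\land x\ne y$.
Then $G\models\varphi$ if and only if $D(X)\models\psi$.
Let $\varphi^*=\gamma_1\land\hat\psi^{\mathrm{act}}$.
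By Lemma~\ref{lem:decode} and Corollary~\ref{cor:invariant}, this sentence is order-invariant, and it holds in $A_G$ if and only if $G\models\varphi$.
We have given an fpt-reduction from first-order model-checking on all graphs, which is $\mathrm{AW}[*]$-complete~\cite{FG06}.
\end{proof}

\end{document}
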